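\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\def\A{\mathbb A}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\Sp{{\rm Sp}}\def\SO{{\rm SO}}
\def\GSp{{\rm GSp}}\def\PGSp{{\rm PGSp}}\def\GSO{{\rm GSO}}\def\GO{{\rm GO}}
\def\GSpin{{\rm GSpin}}\def\spin{{\rm spin}}\def\std{{\rm std}}
\def\Ad{{\rm Ad}\,}\def\Av{{\rm Av}\,}\def\AI{{\rm AI}}\def\Jac{{\rm Jac}}
\def\Sym{{\rm Sym}}\def\sss{{\rm ss}}\def\tG{\widetilde G}

\begin{document}
\title{Triality and the Strong Spin Lifting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chenevier and Gan constructed the weak spin lifting from $\GSp_6$ to $\GL_8$ for cuspidal representations with a generic A-parameter. We remove this hypothesis, over every number field and for every inner form of $\GSp_6$. We also attach a spin parameter to each irreducible representation of $\GSp_6$ over a local field, and prove that for every cuspidal representation of $\GSp_6$ the tensor product of the local lifts at all places is automorphic. The tensor product lifting from $\GL_2\times\GSp_4$ to $\GL_8$ is shown to be strong as well.
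\end{abstract}
\maketitle

\section{\bf Introduction}

The cuspidal representations of $\GSp_6$ with a generic A-parameter go over to $\GL_8$ readily enough; the others require some {\it Persuasion}.\footnote{The practice of consulting Jane Austen on these matters is due to Chenevier and Gan.} This paper supplies it, and then determines what the lifting does at the places that a weak lifting ignores.

\subsection{\bf Weak and strong liftings}
Let $k$ be a number field with ad\`ele ring $\A$. The dual group of $\GSp_6$ has the representation
\[ \spin:\GSpin_7(\C)\longrightarrow\GL_8(\C). \]
A {\it weak spin lift} of an automorphic representation $\pi$ is an automorphic representation $\Pi$ of $\GL_8$ whose Satake parameters satisfy $c(\Pi_v)=\spin(c(\pi_v))$ for almost all $v$. If one exists, then exactly one is isobaric. Langlands' conjecture asks for more: each $\pi_v$ should have a local lift, and the tensor product of all the local lifts should be automorphic.

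Developing an idea from \cite{CL}, Chenevier and Gan \cite{CG} combined triality with the theta correspondence to construct the weak spin lift of a cuspidal $\pi$ whose restriction to $\Sp_6$ has a generic A-parameter. For $\PGSp_6$, they matched Satake parameters at all unramified places and infinitesimal characters at the Archimedean ones. They treated non-generic A-parameters for holomorphic Siegel modular forms of level one over $\mathbb Q$. They also obtained the weak tensor product lifting from $\GL_2\times\GSp_4$ to $\GL_8$. A local spin lifting for $\PGSp_6$, matched with the global one for globally generic representations, appears in the work of Gan and Savin \cite{GS}.

\subsection{\bf Results}
We identify irreducible representations of $\GL_n$ over a local field $F$ with their L-parameters. For an irreducible representation $\pi$ of $\GSp_6(F)$, put $r(\pi)=\spin\circ\phi_\pi$ if $F$ is Archimedean. For $p$-adic $F$, we construct $r(\pi)$ in Theorem \ref{T:local}. It has the form $\spin\circ\tilde\phi$, where $\tilde\phi$ lifts the parameter of $\pi|_{\Sp_6}$, and it is compatible with the Langlands classification. In particular it is the expected parameter when $\pi$ is unramified.

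\begin{thm}\label{T:main}
(i) Every automorphic representation of every inner form of $\GSp_6$ over $k$ has a weak spin lift. It may be chosen to agree with the local Langlands lift at all Archimedean places.

(ii) Let $\pi$ be a cuspidal, or more generally a discrete, automorphic representation of $\GSp_6$. Then
\[ \textstyle\bigotimes'_v r(\pi_v) \]
is an automorphic representation of $\GL_8$. It is isobaric if $\pi|_{\Sp_6}$ has a generic A-parameter.

(iii) Let $\sigma$ be a cuspidal representation of $\GL_2$, and $\Pi_4$ a cuspidal representation of $\GL_4$ of symplectic type, with any similitude character. Then $\bigotimes'_v(\Pi_{4,v}\otimes\sigma_v)$ is an isobaric automorphic representation of $\GL_8$.
\end{thm}

Theorem \ref{T:shape} gives the shape of the isobaric lift for every non-generic A-parameter. The next corollary extends the results of \cite{CG} on level one Siegel modular forms.

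\begin{cor}\label{C:L}
Let $\pi$ be a cuspidal representation of $\GSp_6$ over $k$.

(i) For every cuspidal representation $\tau$ of $\GL_m$, the complete L-function $\prod_vL(s,r(\pi_v)\otimes\tau_v)$ is meromorphic on $\C$, has finitely many poles, and satisfies the standard functional equation.

(ii) Suppose $\pi$ has trivial central character and a generic A-parameter. Then $\prod_vL(s,r(\pi_v))$ is entire, unless almost all $c(\pi_v)$ meet ${\rm G}_2(\C)$. In that case its only poles are simple ones at $s=0,1$.
\end{cor}

We do not claim that the lift $\tilde\phi$ above is unique, so we do not obtain a full local Langlands correspondence for $\GSp_6$. Nor do we say anything at the finite places where an inner form is non-split.

\subsection{\bf The method}
As in \cite{CG}, we pass through $\GSO_8$ and apply triality. The theta lift to $\GSO_8$ can vanish for a non-generic A-parameter, so we replace it by the twisted trace formula for $\GO_8$, and then use the theorem of Cai, Friedberg and Kaplan \cite{CFK}. Extracting weak liftings from a twisted trace formula in this way goes back to Arthur \cite{A1} and Shin \cite{Shi}. Gan, Shin and Takanashi \cite{GST} do so for the automorphism of order three of $D_4$. Our local theory rests on Xu's packets \cite{X1}. The idea of controlling a local spin lift by the Galois representations of Kret and Shin \cite{KS} is taken from \cite{GS}.

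These tools identify the semisimplified parameter at each finite place. This gives (ii) except in one configuration, where the correct parameter and a quadratic twist of it have the same semisimplification. In \S\ref{SS:sign} we exclude the wrong twist by a positivity argument and a cubic base change.

Like \cite{CG}, we use the classification \cite{A1} and the stabilization \cite{MW}. The ingredients that these works had to assume have been supplied in the preprints \cite{AGIKMS} and \cite{HD}.

\section{\bf Groups, Parameters and Triality}

\subsection{\bf The groups}
We consider the split similitude groups
\begin{gather*}
G=\GSp_6,\qquad G'=\GSO_8,\\
H_1={\rm G}(\Sp_4\times\Sp_2),\qquad H_2={\rm G}(\SO_4\times\Sp_2),\qquad H_3=\GSO_6.
\end{gather*}
Their dual groups lie in $\GSpin_8(\C)$. In the case of $G,H_1,H_2,H_3$ they are $\GSpin_7$, $\GSpin_5\cdot\GSpin_3$, $\GSpin_4\cdot\GSpin_3$ and $\GSpin_6$. Let $\std$ be the standard representation of $\GSpin_8(\C)$, and let $r$ be a half-spin representation. On the four subgroups, $r$ restricts to
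\[ \spin,\qquad 4\otimes2,\qquad(2\oplus2')\otimes2'',\qquad4\oplus4'. \]
By a {\it lift} of an automorphic representation of one of these groups, of an inner form or of a Levi subgroup, we mean an isobaric weak lift for $r$. Twisting always means twisting by a character of the similitude factor.

The $H_i$, and the proper Levi subgroups of $G$ and $G'$, are built from general linear groups and $\GSp_4$. They have a local Langlands correspondence \cite{GT}, compatible with cuspidal supports. For these groups, and for all our groups over Archimedean fields, we put $r(\pi)=r\circ\phi_\pi$.

We write $S_d$ for the $d$-dimensional representation of the $\SL_2$ in the Weil--Deligne group. We put
\[ \rho[d]=\rho|\cdot|^{(d-1)/2}\boxplus\dots\boxplus\rho|\cdot|^{(1-d)/2},\qquad [d]={\bf 1}[d]. \]
For a $p$-adic parameter $\phi$, let $\phi^\sss(w)=\phi(w,{\rm diag}(|w|^{1/2},|w|^{-1/2}))$. If $\phi=\bigoplus\phi_i|\cdot|^{x_i}$ with the $\phi_i$ tempered, the {\it exponents} of $\phi$ are the real numbers $x_i$, repeated $\dim\phi_i$ times. The {\it norm} of $\phi$ is the Euclidean norm of its exponents.

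\subsection{\bf The closure order}
Write $\phi\le\phi'$ if the two parameters have the same infinitesimal parameter and the orbit of $\phi$ lies in the closure of that of $\phi'$. The orbits are taken in the variety of monodromy operators in the $p$-adic case, and in the variety of \cite{ABV} in the Archimedean case. We use the following facts.
\begin{itemize}
\item[(O1)] Homomorphisms of dual groups preserve $\le$.
\item[(O2)] For $\GL_n$, one has $\phi\le\phi'$ if and only if $\phi'$ is a subquotient of the standard module of $\phi$. See \cite{Z} in the $p$-adic case. In the Archimedean case this follows from \cite[Cor. 1.25]{ABV} and the parity vanishing of \cite{LV}, as all stabilizers are connected.
\item[(O3)] For any connected reductive group over an Archimedean field, the subquotients of a standard module with parameter $\phi$ have parameters $\ge\phi$ \cite[Cor. 1.25]{ABV}.
\item[(O4)] In any standard module, the subquotients other than the Langlands quotient have exponents of strictly smaller norm \cite{BW}.
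\end{itemize}
A generic representation of $\GL_n$ is maximal for $\le$. In the $p$-adic case it is determined by $\phi^\sss$. By (O2) and \cite{L}, if $\Pi$ is isobaric and $\Pi'_v=\Pi_v$ for almost all $v$, then
\begin{equation}\label{E:L}
\textstyle\bigotimes'_v\Pi'_v\text{ is automorphic}\iff\Pi'_v\ge\Pi_v\text{ for all }v.
\end{equation}

\subsection{\bf Classical parameters}
The {\it classical parameter} of a local or global representation of one of our groups is the parameter that \cite{A1} attaches to its restriction to the isometry group. For $H_1$ and $H_2$ it consists of two halves.

A representation in the discrete part of the trace formula has a classical A-parameter $\psi$, and its local components lie above the finite packets $\Pi_{\psi_v}$. If $\psi$ is discrete, then proper Levi subgroups do not contribute to the $\psi$-part of the trace formula. If $\psi$ is generic, then the local components are irreducible standard modules with classical parameter $\psi_v$ (see \cite[\S3]{X1}). In general, writing $\psi_v$ also for the associated L-parameter, one has for $p$-adic $\Sp_6$
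\begin{equation}\label{E:HLLZ}
\pi\in\Pi_{\psi_v}\ \Longrightarrow\ \phi_\pi\ge\psi_v.
\end{equation}
This is the main theorem of \cite{HLLZ}. It extends to the local components of global parameters, whose packets are irreducibly induced from unitary ones.

\subsection{\bf Liftings from the auxiliary groups}
Over a $p$-adic field, put $\lambda(\pi)=r(\pi)^\sss$ whenever $r(\pi)$ has been defined. For $G'$, we define $\lambda$ in Proposition \ref{P:triality}.

\begin{definition}
Let $\Pi$ be an isobaric representation of $\GL_8$. An irreducible representation $\pi_v$ is {\rm good} (for $\Pi$) if $r(\pi_v)\ge\Pi_v$ when $v$ is Archimedean, and $\lambda(\pi_v)=\Pi_v^\sss$ when $v$ is finite. No condition is imposed at a finite place where the group is a non-split inner form.
\end{definition}

We use the main results of \cite{CFK} in the following form. Every automorphic representation $\pi$ of a split $\GSpin$ group has an isobaric weak lift $\Pi$ for the standard representation of the dual group. At an Archimedean place, the local lift of $\pi_v$ is $\ge\Pi_v$: indeed the lift produced by the converse theorem has this local component, and \eqref{E:L} applies. At a finite place, $\Pi_v$ and $\pi_v$ have the same twisted $\gamma$-factors, so $\Pi_v^\sss$ depends only on the cuspidal support of $\pi_v$.

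\begin{lemma}\label{L:small}
Let $\pi$ be an automorphic representation of some $H_i$, or of a proper Levi subgroup of $G'$ or of an inner form of $G$. For $H_1$, assume that $\std(c(\pi))=c(\psi\boxplus{\bf 1})$ for some isobaric $\psi$. Then $\pi$ has a lift, and every $\pi_v$ is good.
\end{lemma}

\begin{proof}
The analogous statement for the standard representation holds for $\GL_m$ by \eqref{E:L}, and for quaternion algebras by Jacquet--Langlands. For $\GSp_4=\GSpin_5$ it holds by \cite{CFK} and the local-global compatibility in \cite[Thms. 3.1.1, 7.4.1]{GeT}.

Now $\pi$ comes by restriction or descent from an automorphic representation of a product of such groups. Except for $H_1$, the representation $r$ is obtained from their standard representations by sums, twists, duals, $\wedge^2$ for $\GL_4$, and $\GL_2\times\GL_2\to\GL_4$. These liftings are known at all places \cite{K,He,Ra}, and we conclude by (O1).

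For $H_1$ we must form $\Pi_4\boxtimes\sigma$, with $\Pi_4$ and $\sigma$ isobaric on $\GL_4$ and $\GL_2$. If one of them is not cuspidal, the same argument applies \cite{Ra,KSh}. Suppose both are cuspidal, and let $\omega_4$ be the similitude character of $\Pi_4$. Then
\[ (\wedge^2\Pi_4\otimes\omega_4^{-1})\boxplus\Ad\sigma=\psi\boxplus{\bf 1}\boxplus{\bf 1}. \]
The left side is a sum of unitary cuspidal representations \cite{K}, and its partial L-function has at most a simple pole at $s=1$ \cite{Sha}. This is a contradiction.
\end{proof}

\begin{prop}\label{P:triality}
One can attach a semisimple parameter $\lambda(\Sigma)$ to each irreducible representation $\Sigma$ of $G'$ over a $p$-adic field, so that every automorphic representation of $G'$ has a lift and has good local components. The map $\lambda$ commutes with twisting and factors through the cuspidal support. If $\Sigma$ is a subquotient of the representation induced from an irreducible representation $\delta$ of a proper Levi subgroup, then $\lambda(\Sigma)=\lambda(\delta)$.
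\end{prop}

\begin{proof}
Triality gives an isogeny $\GSpin_8\to G'$ whose dual, followed by the standard representation of $\GSO_8(\C)$, is $r$ \cite[\S6.1]{CG}. Pull back an automorphic representation $\Sigma$ along it and apply \cite{CFK} to an automorphic constituent. This gives the lift $\Pi$ and the Archimedean assertion.

The group $G'(k)$ is dense in $G'(k_v)$, so it permutes the constituents of the pullback of $\Sigma_v$ transitively. Each of them therefore occurs in an automorphic constituent. Hence $\Pi_v^\sss$ depends only on the cuspidal support of $\Sigma_v$, and we call it $\lambda(\Sigma_v)$. Every irreducible representation is a local component of an automorphic one, as one sees by globalizing its cuspidal support. The same globalization and Lemma \ref{L:small} give the last assertion.
\end{proof}

\section{\bf Twisted Endoscopy for $\GO_8$}

Let $\tG=\GO_8\smallsetminus\GSO_8$, viewed as a twisted space under $G'$ with trivial character. By a character of $\tG$ we mean a twisted character of $G'$. The derived groups of $\GSpin_7(\C)$ and $\GSpin_8(\C)$ are simply connected, so the relevant centralizers are connected and the endoscopic data are split. The elliptic endoscopic groups are (see \cite[\S2]{X1})
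\[ G,\ H_2,\ H_3\ \text{ for the inner forms of }G,\qquad G,\ H_1\ \text{ for }\tG. \]
We write $T$ for every endoscopic transfer of stable virtual characters.

\subsection{\bf Local transfer}
A {\it stable standard character} is one induced from the sum of the members of an essentially tempered packet of a Levi subgroup. The facts below are due to Xu \cite[Thm. 1.2 and \S4, especially Thm. 4.6]{X1}. See also \cite{A2} for (E1), and \cite{She,Me} over Archimedean fields.
\begin{itemize}
\item[(E1)] The stable standard characters of $G$ or $H_i$ form a basis of the stable virtual characters.
\item[(E2)] The transfer of a tempered packet to $G$ or $\tG$ is a combination, with nonzero coefficients, of the members of one tempered packet. This packet has the expected classical parameter. Over an Archimedean field it has the expected L-parameter, and the same holds for inner forms of $G$, where it may be empty.
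\item[(E3)] Up to the outer automorphism of an orthogonal factor, the tempered packets with a given classical parameter are twists of one another. The twists fixing such a packet are generated by the determinants of the irreducible orthogonal summands of that parameter.
\end{itemize}
Transfer commutes with twisting and parabolic induction, and is invariant under the outer automorphism of the orthogonal factor of $H_2$ or $H_3$. The stabilizer in (E3) is the same before and after transfer. We deduce:
\begin{itemize}
\item[(E4)] If two stable standard characters have the same classical parameter, their transfers to $G$ or $\tG$ are equal or have no standard character in common. Distinct stable standard characters of $G$ have nonzero transfers to $\tG$ with no standard character in common.
\end{itemize}

\subsection{\bf Trace formulas}
After twisting, we take central characters to be unitary and trivial on $\R_{>0}$. Let $V$ be a sufficiently large finite set of places. A {\it family} $c$ consists of semisimple classes in $\GSpin_8(\C)$ for $v\notin V$, together with infinitesimal characters at the Archimedean places. Let $I^X_c$ and $SI^X_c$ be the parts of the discrete and stable discrete trace formulas of $X$ which are unramified outside $V$ and lie over $c$. They are distributions on $X(k_V)$.

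By \cite[X.8.1]{MW} (compare \cite{Shi}), for an inner form $G^\dagger$ of $G$ we have
\begin{align}
I^{G^\dagger}_c&=T(SI^G_c)+a_2T(SI^{H_2}_c)+a_3T(SI^{H_3}_c),\label{E:G}\\
I^{\tG}_c&=b_0T(SI^G_c)+b_1T(SI^{H_1}_c),\label{E:tw}
\end{align}
with positive constants. Let ${\rm Av}$ denote the average under conjugation by $(\GSp_4\times\GL_2)(k_V)$ on $H_1$, and by $(\GSO_4\times\GL_2)(k_V)$ on $H_2$. These groups act on characters through the finite group $k_V^\times/k_V^{\times2}$. Then, for a constant $a$,
\begin{equation}\label{E:H}
SI^{H_3}_c=I^{H_3}_c,\qquad SI^{H_2}_c=\Av I^{H_2}_c,\qquad SI^{H_1}_c=\Av I^{H_1}_c-aT(SI^{H_2}_c).
\end{equation}
Indeed, $H_3$ has no proper elliptic endoscopic data. For $H_1$ and $H_2$, the only proper split elliptic datum is $H_2$ in $H_1$. A non-split datum meets the second component of the centralizer of its semisimple element, and so defines a quadratic Hecke character $\eta\neq1$. It contributes only if $\eta$ is unramified outside $V$. By the equivariance of transfer factors \cite[\S5.1]{KoS}, its contribution transforms under $k_V^\times/k_V^{\times2}$ by $\eta|_{k_V^\times}$. This character is nontrivial once $V$ generates the class group, so ${\rm Av}$ kills the contribution.

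For $X=G$ or $H_i$, the distribution $I^X_c$ is a finite combination of irreducible characters, because $c$ leaves finitely many possibilities for the classical parameter and the central character. By \eqref{E:G} and \eqref{E:H}, so is $SI^X_c$.

\subsection{\bf A non-cancellation lemma}

\begin{lemma}\label{L:glob}
Let $(H,X)$ be one of $(H_2,G)$, $(H_3,G)$, $(G,\tG)$, $(H_1,\tG)$. Let $\pi$ be a cuspidal representation of $H$ with family $c$ and generic classical parameter $\psi$. For $H_1$ and $H_2$, assume that both halves of $\psi$ are cuspidal. Let $u\ne v$ be finite places such that $\pi_u$ is a discrete series and $\pi_v$ lies in a tempered packet $\Theta$. Then every member of the packet supporting $T(\Theta)$ is the $v$-component of a representation occurring in $I^X_c$.
\end{lemma}

\begin{proof}
The hypotheses imply that all representations in $I^H_c$ have classical parameter $\psi$. They therefore occur with positive multiplicities, and are discrete series at $u$.

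Take the sum of the pseudo-coefficients of the members of the packet of $\pi_u$ and of its outer conjugate. This is a stable cuspidal function, so its transfers to the proper endoscopic groups of $H$ vanish. By \cite[I.4.11, I.4.12]{MW}, it is the transfer of a function $f_u$ on $X(k_u)$ whose other elliptic transfers vanish.

Insert $f_u$ in \eqref{E:G} or \eqref{E:tw}. On $X(k_{V\smallsetminus u})$ we obtain a nonzero multiple of $T(D)$, where $D$ is stable, has nonnegative coefficients, and contains $\pi_{V\smallsetminus u}$. Thus $D$ is a positive combination of stable standard characters, all with the same classical parameter at each place. By (E4) nothing cancels in $T(D)$.
\end{proof}

By \cite{Cl}, applied to the isometry group, one can find a cuspidal $\pi$ with prescribed discrete series components, up to twist, at finitely many places.

\section{\bf Local Spin Parameters}

\begin{thm}\label{T:local}
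Let $F$ be $p$-adic. There is a map $\pi\mapsto r(\pi)$ from irreducible representations of $G(F)$ to $8$-dimensional L-parameters, which commutes with twisting, is constant on tempered packets, and has the following properties.

(i) We have $r(\pi)=\spin\circ\tilde\phi$, where $\tilde\phi$ is a $\GSpin_7(\C)$-valued lift of the classical parameter of $\pi$ whose similitude character is the central character of $\pi$. If the standard module of $\pi$ is a summand of the representation induced from an essentially discrete series $\delta$ of a proper Levi subgroup, then $r(\pi)=r(\delta)$.

(ii) The parameter $\lambda(\pi)=r(\pi)^\sss$ depends only on the cuspidal support of $\pi$.

(iii) Let $\Theta$ be a stable standard character of an elliptic endoscopic group. On $G$, the standard modules in $T(\Theta)$ have $r=r(\Theta)$. On $\tG$, they have $\lambda=r(\Theta)^\sss$.
\end{thm}

We first record a consequence of local-global compatibility for $\GL_n$.

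\begin{lemma}\label{L:galois}
Let $k$ be totally real, and let $\Pi$ be an isobaric representation of $\GL_8$ with $\Pi\simeq\Pi^\vee\otimes\omega$, where $\omega$ has finite order and is trivial at the real places. Assume that the infinitesimal character at each real place consists of eight distinct integers. Assume also that almost all Satake parameters of $\Pi$ are unitary and are the Frobenius classes of a semisimple $\ell$-adic representation $R$. Then, for finite $v\nmid\ell$, $\Pi_v$ is tempered and is the Frobenius-semisimple Weil--Deligne representation of $R$ at $v$.
\end{lemma}

\begin{proof}
The cuspidal summands $\Pi_i$ are unitary, since their Satake parameters are. A generic unitary representation of $\GL_n(\R)$ with integral infinitesimal character is tempered, and that character is then stable under $x\mapsto-x$. Regularity now forces $\Pi_i\simeq\Pi_i^\vee\otimes\omega$. So each $\Pi_i$ is, up to twist, regular algebraic and polarizable. By \cite[Thm. 2.1.1]{BLGGT} and \cite{Ca}, it is tempered and has a Galois representation compatible with it at all $v\nmid\ell$. The sum of these is $R$, by Chebotarev's theorem.
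\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
{\it Step 1: reduction to discrete packets.} If $\pi$ is not essentially a discrete series, we define $r(\pi)$ by the second sentence of (i). The transfers between proper Levi subgroups reduce to the transfer from $\GSO_4$ to $\GSp_4$ and to the twisted transfers to $\GO_{2m}$ with $m\le3$. Lemma \ref{L:glob} holds for these pairs with the same proof, and local-global compatibility is known on both sides. Hence these transfers respect L-parameters (see also \cite{ChG}). So does the transfer from $H_2$ to $H_1$, which comes from the first of them by restriction. It remains to treat discrete packets $\Theta$, and we may do so up to twist.

{\it Step 2: from $G$ to $\tG$.} Choose a totally real field $k$ with $k_v=F$. Choose a cuspidal $\pi$ with $\pi_v\in\Theta$, with a twisted Steinberg component at some $u\ne v$, and with discrete series at the real places. We arrange that its central character has finite order and is trivial at the real places, and that $r$ maps each infinitesimal character to eight distinct integers. The classical parameter $\psi$ is then cuspidal \cite[\S2]{KS}, regular algebraic and tempered.

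By Lemma \ref{L:glob} and Proposition \ref{P:triality}, $\pi$ has a lift $\Pi$, and
\begin{equation}\label{E:def}
\lambda(\Sigma)=\Pi_v^\sss\quad\text{for every $\Sigma$ occurring in }T(\Theta).
\end{equation}
By \cite[Thm. A]{KS}, almost all Satake parameters of $\pi$ are the Frobenius classes of a $\GSpin_7$-valued $\ell$-adic representation, with $\ell\neq p$. Let $\tilde\phi$ be its Frobenius-semisimple Weil--Deligne parameter at $v$. By local-global compatibility for $\psi$, it lifts $\psi_v$, and its similitude character is the central character of $\pi_v$. By Lemma \ref{L:galois}, $\spin\circ\tilde\phi=\Pi_v$ is tempered.

Put $r(\Theta)=\Pi_v$. A tempered parameter is determined by its semisimplification, so \eqref{E:def} shows that this is independent of the choices and commutes with twisting. We have proved (i), and (iii) for $(G,\tG)$.

{\it Step 3: from $H_1$ to $\tG$.} Globalize $\Theta$ in the same way, inside $\pi_4\boxtimes\sigma$ on $\GSp_4\times\GL_2$. Again there is a lift $\Pi$ satisfying \eqref{E:def}. Apply Lemma \ref{L:galois} to the tensor product of the Galois representations of $\sigma|\cdot|^{-1/2}$ and of the transfer of $\pi_4|\cdot|^{1/2}$ to $\GL_4$. It gives $\Pi_v=r(\Theta)$.

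{\it Step 4: from $H_2$ or $H_3$ to $G$.} Globalize $\Theta$ to a cuspidal representation whose classical parameter at $u$ is $(\rho\boxtimes S_2,\,S_3)$ for $H_2$, and $\Ad\rho\oplus S_3$ for $H_3$. Here $\rho$ is an irreducible $2$-dimensional representation of the Weil group with trivial determinant. By Lemma \ref{L:small} there is a lift $\Pi$, with $\Pi_v^\sss=r(\Theta)^\sss$.

Let $P$ be the packet supporting $T(\Theta)$. The parameter for $\Sp_6$ at $u$ is discrete. So Lemma \ref{L:glob} gives a cuspidal representation of $G$ with lift $\Pi$ and generic parameter, which is a discrete series at $u$ and lies in $P$ at $v$. Apply Lemma \ref{L:glob} again, to this representation and the pair $(G,\tG)$. With Steps 1 and 2, it gives $r(P)^\sss=\Pi_v^\sss$. Since $r(P)$ and $r(\Theta)$ are tempered, they are equal.

{\it Step 5: cuspidal supports.} Let $\Theta$ be a discrete packet of $G$, and let $\Theta_M$ be its Jacquet module for a proper Levi subgroup $M$. By \cite[\S6 and App. C]{X3}, $\Theta_M$ is stable and $T(\Theta_M)$ is the Jacquet module of $T(\Theta)$ for the corresponding Levi subspace of $\tG$. There is just one term in that formula, as $G$ and $\tG$ have the same Weyl group. Thus $T(\Theta_M)$ involves only representations with $\lambda=r(\Theta)^\sss$. By Step 1 and (E4) for $M$, the same holds for $\Theta_M$. Since $\Theta$ has positive coefficients, it holds for the Jacquet module of each member. This proves (ii).
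\end{proof}

\section{\bf Spin Lifting for All Automorphic Representations}

In view of \eqref{E:L}, the following result implies Theorem \ref{T:main}(i).

\begin{thm}\label{T:weak}
Every automorphic representation $\pi$ of an inner form $G^\dagger$ of $G$ has a lift $\Pi$, and every $\pi_v$ is good.
\end{thm}

\begin{proof}
Call a virtual character good if it is a combination of good irreducible characters. If the Langlands quotient of a standard module is good, then so are all its subquotients. This follows from (O1) and (O3) at Archimedean places, and from the fact that $\lambda$ factors through cuspidal supports at finite places. Goodness can therefore be tested in the basis of standard characters, on $\tG$ as well. It follows that parabolic induction preserves goodness. So do all our transfers, by (E1), (E2) and Theorem \ref{T:local}.

Together with Lemma \ref{L:small}, this proves the theorem for the constituents of representations induced from proper Levi subgroups. So let $\pi$ be cuspidal, with family $c$. If $\pi$ has no lift, we agree that only the zero character is good. We claim that $SI^G_c$ is good.

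By Lemma \ref{L:small} and \eqref{E:H}, $SI^{H_2}_c$ and $SI^{H_3}_c$ are good. We may assume $SI^G_c\ne0$. Then one of $I^G_c$, $I^{H_2}_c$, $I^{H_3}_c$ is nonzero, and in each case $\std(c)=c(\psi\boxplus{\bf 1})$ for an isobaric $\psi$. Hence $SI^{H_1}_c$ is good, by Lemma \ref{L:small} and \eqref{E:H}. Also $I^{\tG}_c$ is good, by Proposition \ref{P:triality}. So \eqref{E:tw} shows that $T(SI^G_c)$ is good on $\tG$. By (E4), a stable standard character in $SI^G_c$ which is not good would leave an uncancelled term in this transfer, and that term would not be good. This proves the claim.

Now \eqref{E:G} shows that $I^{G^\dagger}_c$ is good. The terms coming from proper Levi subgroups are good. Hence so is the $c$-part of the discrete spectrum, in which $\pi_V$ has positive multiplicity. Thus the lift exists and $\pi_V$ is good. Finally, $V$ can contain any given place.
\end{proof}

\section{\bf Shape of the Spin Lifting}

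From now on $\pi$ is a discrete automorphic representation of $G$, with unitary central character $\omega$, classical parameter $\psi$ and lift $\Pi$. A unitary cuspidal representation $\Pi_i$ of $\GL_n$ is {\it $\omega$-orthogonal} if $L^V(s,\Pi_i,\Sym^2\otimes\omega^{-1})$ has a pole at $s=1$.

\subsection{\bf Generic case}
The following is essentially contained in \cite{CG}.

\begin{prop}\label{P:generic}
Suppose $\psi$ is generic. Then $\Pi$ is a sum of distinct $\omega$-orthogonal representations, or $\Pi=\tau\boxplus(\tau^\vee\otimes\omega)$ with $\tau$ unitary cuspidal on $\GL_4$.
\end{prop}

\begin{proof}
By \cite[\S\S3.5, 6.1]{CG}, which use \cite{X2}, $\pi$ is nearly equivalent to a globally generic cuspidal representation. The theta lift of the latter to $G'$ is globally generic and has the same family. If it is cuspidal, pull it back to $\GSpin_8$; the description of the image of the generic lifting in \cite{AS} gives the first alternative. Otherwise the family comes from a cuspidal representation of a proper Levi subgroup of $G'$. Its image under $\std$ is $\psi\boxplus{\bf 1}$, with $\psi$ discrete and generic. So this Levi subgroup is $\GL_1\times\GSO_6$, with the trivial character on $\GL_1$, which gives the second alternative.
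\end{proof}

\subsection{\bf Non-generic case}
In the table, $\chi^2=1$, the $\psi_m$ are generic orthogonal parameters of dimension $m$, and $\tau$ is cuspidal on ${\rm PGL}_2$. The six rows correspond to the six nonzero nilpotent orbits of $\mathfrak{so}_7$. In rows 2 and 3 we have $\chi=\det\psi_2\neq1$, and $\AI$ denotes automorphic induction from the quadratic field of $\chi$.

\begin{thm}\label{T:shape}
If $\psi$ is not generic, then $\Pi$ is given by the following table.
\[
\begin{array}{c|l|l}
&\psi&\Pi\\ \hline
1&[7]&\mu[7]\boxplus\mu\\
2&\chi[5]\boxplus\psi_2&\AI(\xi)[4]\\
3&\psi_2[3]\boxplus\chi&\AI(\xi)[3]\boxplus\AI(\xi^2/\xi')\\
4&\chi[3]\boxplus\psi_4&\rho[2]\\
5&\tau[2]\boxplus[3]&\mu[3]\boxplus(\tau\otimes\mu)[2]\boxplus\mu\\
6&\tau[2]\boxplus\psi_3&\sigma[2]\boxplus(\sigma\boxtimes\tau)
\end{array}
\]
Here $\mu$ and $\xi$ are unitary Hecke characters, and $\xi'$ is the Galois conjugate of $\xi$. The representations $\rho$ of $\GL_4$ and $\sigma$ of $\GL_2$ are sums of unitary cuspidal ones, with $\Ad\sigma=\psi_3$ and $\omega_\sigma=\omega$.
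\end{thm}

\begin{proof}
Write $\Pi=\boxplus_i\Pi_i|\cdot|^{s_i}$, with $\Pi_i$ unitary cuspidal and $s_i$ real. At an unramified place, the exponents of the $i$-th summand have mean $s_i$ and lie within $\frac12-\frac1{65}$ of $s_i$ \cite{LRS}. For almost all $v$, the class $c(\pi_v)$ is the product of ${\rm diag}(q_v^{1/2},q_v^{-1/2})$ in the Arthur $\SL_2$ and an element $t_v$ commuting with this $\SL_2$. In the six rows, $\SL_2$ acts on $\spin$ through the partitions
\[ (7,1),\quad(4,4),\quad(3,3,1,1),\quad(2,2,2,2),\quad(3,2,2,1),\quad(2,2,1,1,1,1). \]
Let $d$ be the largest part, and let $a_v$ be the action of $t_v$ on the corresponding multiplicity space.

In rows 1 to 4 all parts have the same parity, so the exponents of $\Pi_v$ form clusters around points of $\frac{d-1}2+\Z$. The clusters have radius $0$ in rows 1 to 3. In row 4 their radius is at most the largest exponent of $\psi_{4,v}$. This is less than $\frac12$, and it is arbitrarily small for suitable $v$, by the weak Ramanujan property for $\GL_n$ with $n\le4$ \cite{K}. At such places each summand has its exponents in a single cluster, so $s_i\in\frac{d-1}2+\Z$. At almost every place, the exponents of the $i$-th summand must then lie in the cluster around $s_i$.

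Hence the sum $\rho$ of the $\Pi_i$ with $s_i=\frac{d-1}2$ has Satake parameters $a_v$. This settles rows 1 and 4. In rows 2 and 3, $a_v$ has trace zero whenever $\chi_v\ne1$. So $\rho\simeq\rho\otimes\chi$, and $\rho=\AI(\xi)$ for some $\xi$. In row 3, if $a_v$ has eigenvalues $x,y$, then $t_v$ has eigenvalues $x^2/y,\,y^2/x$ on the $\SL_2$-invariants. This gives the second summand.

In rows 5 and 6 we have $c(\Pi_v)=z_v\,c(\Pi^0_v)$ with $|z_v|=1$. Here $\Pi^0$ is the entry of the table formed with $\mu=1$, or with any unitary $\sigma^0$ such that $\Ad\sigma^0=\psi_3$. Thus
\[ L^V(s,\Pi\times\overline\Pi)=L^V(s,\Pi^0\times\overline{\Pi^0}). \]
Comparing the rightmost poles gives $\max s_i=\frac{d-1}2$.

The exponents $\pm e$ of $\sigma^0_v$ and $\pm f$ of $\tau_v$ satisfy $0\le e,f<\frac18$ \cite{K}. In row 5, a summand with mean exponent $1$ is therefore a character, and it shows that $z_v=c(\mu_v)$ for a Hecke character $\mu$. In row 6 the exponents of $\Pi_v$ are $\frac12\pm e$, $\pm e\pm f$ and $-\frac12\pm e$. A summand with mean exponent $\frac12$ can involve only the first two. So $a_v$, or one of its eigenvalues, is automorphic. Since $\det a_v=c(\omega_v)$, in both cases $a_v=c(\sigma_v)$ for some $\sigma$ as in the statement.
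\end{proof}

\section{\bf The Strong Spin Lifting}

We now prove Theorem \ref{T:main}(ii). By \eqref{E:L}, we must show that
\begin{equation}\label{E:goal}
r(\pi_v)\ge\Pi_v\quad\text{for all }v.
\end{equation}
For generic $\psi$ this forces equality, since $\Pi_v$ is then generic. Theorem \ref{T:weak} gives \eqref{E:goal} at the Archimedean places. So let $v$ be finite; we know that $r(\pi_v)^\sss=\Pi_v^\sss$.

\subsection{\bf Generic case}

\begin{lemma}\label{L:close}
Let $\Pi$ have one of the two forms in Proposition \ref{P:generic}. Let $\phi$ be a parameter valued in $\GO_8(\C)$, with similitude character $\omega_v$ and exponents $x_1\ge\dots\ge x_8$. If $\phi^\sss=\Pi_v^\sss$ and $x_1+x_2<1$, then $\phi=\Pi_v$.
\end{lemma}

\begin{proof}
It suffices to show that $\phi$ is generic. If it is not, two of its segments are linked, and their exponents differ by at least $1$. As $x_{9-i}=-x_i$ and $x_1+x_2<1$, these exponents are $x_1$ and $x_8$, each of multiplicity one. So the segments are characters $\nu|\cdot|^{\pm1/2}$ with $\nu^2=\omega_v$, and all other exponents lie in $(-\frac12,\frac12)$.

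Replacing these two characters by $\nu\boxtimes S_2$ gives a generic parameter, which must be $\Pi_v$. Since $\phi\otimes\nu^{-1}$ is orthogonal, $\nu\boxtimes S_2$ has even multiplicity in $\phi$, hence odd multiplicity in $\Pi_v$. This is impossible if $\Pi=\tau\boxplus(\tau^\vee\otimes\omega)$.

In the other case, note that $\omega_v(-1)=1$. Choose a quadratic extension $k'/k$ which is split at $v$, non-split wherever $\omega_w(-1)=-1$, and ramified at some place where $\Pi$ is unramified. The base change $\omega'$ of $\omega$ is trivial on $\mu_2(\A_{k'})$, so it is the square of a Hecke character $\nu'$. The base change $\Pi_i'$ of each summand is cuspidal \cite{AC}. It is $\omega'$-orthogonal, because twisted symmetric square L-functions do not vanish at $s=1$ \cite{Sha}. By \cite[Thms. 1.4.2, 1.5.3]{A1}, the local parameters of $\Pi'_i\otimes\nu'^{-1}$ are orthogonal. Hence $\nu\boxtimes S_2$ has even multiplicity in $\Pi_v$, a contradiction.
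\end{proof}

If $\psi$ is generic, then $\psi_v$ has exponents $0,\pm e_i$ with $\frac12>e_1\ge e_2\ge e_3\ge0$. The exponents of $r(\pi_v)$ are $\frac12(\pm e_1\pm e_2\pm e_3)$. So $x_1+x_2=e_1+e_2<1$, and the lemma gives $r(\pi_v)=\Pi_v$.

\subsection{\bf Non-generic case}\label{SS:nongen}
Write $r(\pi_v)=\spin\circ\tilde\phi$ as in Theorem \ref{T:local}(i). By \eqref{E:HLLZ}, the monodromy operator of $\tilde\phi$ degenerates to a conjugate of that of $\psi_v$. It already does so under the identity component of the centralizer of the infinitesimal parameter in $\SO_7(\C)$, and this component lifts to the centralizer of $\tilde\phi^\sss$. So there is a lift $\tilde\psi$ of $\psi_v$, with similitude character $\omega_v$, such that
\[ \Phi:=\spin\circ\tilde\psi\le r(\pi_v),\qquad\Phi^\sss=\Pi_v^\sss. \]

In rows 1 to 3, neither $\Phi$ nor $\Pi_v$ has monodromy, so $\Phi=\Pi_v$. In row 4, $\Phi=\rho'[2]$ where $\rho'$ has exponents in $(-\frac12,\frac12)$. Then $\rho'$ and $\rho_v$ are generic with the same semisimplification, so again $\Phi=\Pi_v$.

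We treat rows 5 and 6 together by putting $\sigma=\mu[2]$ in row 5. Then
\[ \psi_v=\tau_v[2]\oplus\Ad\sigma_v,\qquad\Pi_v=\sigma_v\otimes(\tau_v\oplus[2]). \]
Thus $\Pi_v$ also comes from a lift of $\psi_v$ with similitude character $\omega_v$. Hence $\Phi=\Pi_v\otimes\epsilon$, where $\epsilon^2=1$ and $\epsilon$ fixes $\Pi_v^\sss$. If $\tau_v$ is special, write $\tau_v=\eta\boxtimes S_2$ with $\eta^2=1$. Otherwise put $\eta=1$.

Let $w$ be an element of the Weil group with $\epsilon(w)=-1$ and $\eta(w)=1$. Then
\[ {\rm tr}\,\sigma_v^\sss(w)\cdot\bigl({\rm tr}\,\tau_v^\sss(w)+|w|^{1/2}+|w|^{-1/2}\bigr)=0. \]
If $|w|\neq1$ the second factor is nonzero, as $\tau_v$ is generic and unitary. So ${\rm tr}\,\sigma_v^\sss(w)=0$. This extends to $|w|=1$: for suitable $N$, the function $n\mapsto{\rm tr}\,\sigma_v^\sss(w\,{\rm Fr}^{Nn})$ is a sum of exponentials vanishing for all $n\ne0$. Hence $\epsilon$ fixes $\sigma_v^\sss\otimes({\bf 1}\oplus\eta)$. Following one irreducible summand, we see that $\epsilon$ or $\epsilon\eta$ fixes $\sigma_v^\sss$, and therefore fixes $\sigma_v$.

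Suppose now that \eqref{E:goal} fails at $v$. Then $\Phi=\Pi_v\otimes\eta\ne\Pi_v$. In particular $\eta\ne1$, and no $\eta|\cdot|^j$ with $j\in\Z$ occurs in $(\Ad\sigma_v)^\sss$. There are three orthogonal parameters with the same semisimplification as $\tau_v[2]$, namely
\[ \alpha_0=\eta[3]\oplus\eta\ <\ \alpha_1=(\eta\boxtimes S_2)[2]\ <\ \alpha_2=\eta\boxtimes(S_3\oplus S_1). \]
By \eqref{E:HLLZ}, the classical parameter of $\pi_v$ is $\alpha_i\oplus\beta$ with $i\ge1$ and $\beta\ge\Ad\sigma_v$.

If $i=2$, every element on which $\eta$ is $-1$ has an eigenvalue $-1$ in $\SO_7(\C)$, and so has trace zero in $\spin$. Thus $\eta$ fixes $r(\pi_v)$, and \eqref{E:goal} holds after all.

Next suppose $i=1$ and $\beta\ne\Ad\sigma_v$. Since $\Ad\sigma_v$ is generic in row 6, we are in row 5 and $\beta=S_3$. Comparing semisimplifications gives
\[ r(\pi_v)=(\mu'\boxtimes S_2)[2]\ \oplus\ \mu'\eta\boxtimes(S_3\oplus S_1),\qquad\mu'\in\{\mu_v,\mu_v\eta\}. \]
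For either value of $\mu'$, this is $\ge\Pi_v=\mu_v[3]\oplus\mu_v\oplus(\mu_v\eta\boxtimes S_2)[2]$.

The only possibility left is the following:
\begin{equation}\label{E:bad}
J:=\pi_v\text{ has classical parameter }\psi_v,\quad\text{and}\quad r(J)=\Pi_v\otimes\eta\ne\Pi_v.
\end{equation}

\subsection{\bf The last sign}\label{SS:sign}
Twisted $\gamma$-factors cannot exclude \eqref{E:bad}, since $r(J)$ and $\Pi_v$ have the same semisimplification. We use a local instability instead.

\begin{lemma}\label{L:unstable}
Let $\psi_v=\alpha_1\oplus\Ad\sigma_v$ be as above. No nonzero combination $D$ of members of $\Pi_{\psi_v}$ with nonnegative coefficients is stable on $\Sp_6(k_v)$.
\end{lemma}

\begin{proof}
Infinitesimal parameters for $\Sp_6$ depend only on cuspidal supports (M{\oe}glin; see \cite{X3}). So a stable $D$ is a combination of the stable standard characters $\Theta_{i,\beta}$ attached to the parameters $\alpha_i\oplus\beta$, with $\beta^\sss=(\Ad\sigma_v)^\sss$.

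Let $\Jac_x$ denote the $\eta|\cdot|^x$-part of the Jacquet module for $\GL_1\times\Sp_4$. Let $E_\beta$ be the stable standard character of $\Sp_4$ attached to $\eta\oplus\eta\oplus\beta$. The geometric lemma for $i=0,1$, and \cite[\S\S6, 7]{X3} for $i=2$, give
\[ \Jac_1\Theta_{i,\beta}=E_\beta\ \ (i=0,1,2),\qquad \Jac_{-1}\Theta_{i,\beta}=\begin{cases}E_\beta&(i=0),\\0&(i=1,2).\end{cases} \]
The only Jordan block of $\psi_v$ on the line of $\eta$ is $(\eta,2,2)$. So $\Jac_{\pm1}$ kills every member of $\Pi_{\psi_v}$, by a result of M{\oe}glin \cite[Prop. 8.3]{X4}. Hence
\[ D=\textstyle\sum_\beta m_\beta(\Theta_{1,\beta}-\Theta_{2,\beta}). \]
Choose $\beta$ of largest norm with $m_\beta\ne0$. By (O4), a representation with parameter $\alpha_1\oplus\beta$ has coefficient $m_\beta$ in $D$. So $m_\beta>0$.

Now take a representation with parameter $\alpha_2\oplus\beta$ whose component group character has opposite signs on $\eta\boxtimes S_3$ and $\eta\boxtimes S_1$. By M{\oe}glin's description of cuspidal supports \cite{X3}, its cuspidal support has no factor $\eta|\cdot|^j$. It therefore occurs in no $\Theta_{1,\beta'}$, and its coefficient in $D$ is $-m_\beta<0$. This is a contradiction.
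\end{proof}

\begin{prop}
Case \eqref{E:bad} does not occur.
\end{prop}

\begin{proof}
For a virtual character $D$ of $G(k_V)$, expand $D$ in standard characters at $v$. Let $B(D)$ be the coefficient of the standard module of $J$. It is a virtual character of $G(k_{V\smallsetminus v})$.

{\it Step 1: positivity.} Let $c_1$ be any family for $G$ with a lift whose $v$-component is $\Pi_v$, and with a discrete classical A-parameter whose $v$-component is $\psi_v$. Then $I^G_{c_1}$ is a part of the discrete spectrum. By \eqref{E:HLLZ}, (O2) and (O4), its $v$-components have norm at most that of $J$. By (O4) again,
\[ B(I^G_{c_1})=\sum_{\pi':\ \pi'_v\simeq J}m(\pi')\,\pi'_{V\smallsetminus v}, \]
which has nonnegative coefficients.

The groups $H_2$ and $H_3$ are built from general linear groups. By \eqref{E:L}, (O1) and (O2), the standard characters in $SI^{H_2}_{c_1}$ and $SI^{H_3}_{c_1}$ have $r\ge\Pi_v$ at $v$. But $r(J)\not\ge\Pi_v$, since the two are distinct and have the same norm. By Theorem \ref{T:local}(iii), $B$ kills the transfers of these two distributions. So \eqref{E:G} shows that
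\[ B(I^G_{c_1})=B(SI^G_{c_1})\quad\text{is stable.} \]

{\it Step 2: two places.} Suppose that $V$ contains a second place $w$ with the same completion and the same local A-parameter as $v$. Then $B(I^G_{c_1})=0$. Otherwise, take the coefficient of a suitable irreducible representation of $G(k_{V\smallsetminus\{v,w\}})$ and restrict it to $\Sp_6(k_w)$. This contradicts Lemma \ref{L:unstable}.

{\it Step 3: producing a second place.} Choose a cyclic cubic extension $k'/k$ which is split at $v$ and ramified at a place where $\psi$ is unramified. The base change of $\psi$ is then still discrete \cite{AC}. Enlarge $V$ accordingly, and let $c'$ be the base change of the family $c$ of $\pi$. Consider the twisted space $Y={\rm Res}_{k'/k}G\rtimes\theta$, where $\theta$ generates the Galois group.

The elliptic endoscopic groups of $Y$ are $G$, $H_2$ and $H_3$, with the diagonal L-embeddings. Indeed, a semisimple element of $\widehat G^3\hat\theta$ is conjugate to some $(t,t,t)\hat\theta$, whose class depends only on that of $t^3$. Its centralizer is isomorphic to the connected group ${\rm Cent}(t^3,\widehat G)$, on which the Weil group acts by inner automorphisms. In the elliptic case $t^3$ has order at most $2$ modulo the center, so $t$ can be chosen central in this centralizer.

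The stabilization \cite[X.8.1]{MW} therefore reads
\[ I^Y_{c'}=\sum_{c_1}\bigl(d_0T(SI^G_{c_1})+d_2T(SI^{H_2}_{c_1})+d_3T(SI^{H_3}_{c_1})\bigr),\qquad d_0>0, \]
where $c_1$ runs over the families with base change $c'$. Since $v$ splits, the twisted character of $\pi'_v\boxtimes\pi'_v\boxtimes\pi'_v$ is identified with the character of $\pi'_v$, and the transfers at $v$ become the ordinary ones. So we can apply $B$ to both sides.

The left side involves only discrete automorphic representations of $G$ over $k'$ with family $c'$. There are three places above $v$. By Step 2 over $k'$, none of these representations has component $J$ at such a place. So $B(I^Y_{c'})=0$.

If $c_1$ contributes to the right side, its lift and its classical parameter have the same base changes as $\Pi$ and $\psi$. So Step 1 applies to $c_1$. We conclude that
\[ D=\textstyle\sum_{c_1}B(I^G_{c_1}) \]
has zero transfer to $Y(k_{V\smallsetminus v})$. Now $D$ is a finite sum of characters of unitary representations, and it contains $\pi_{V\smallsetminus v}$. Testing against an approximate identity shows that $D$ does not vanish identically near $1$. The transfer of $D$ takes the value $D(g^3)$ at $g\theta$, for $g\in G(k_{V\smallsetminus v})$ with $g^3$ strongly regular. Since cubes fill a neighbourhood of $1$, this transfer is nonzero, a contradiction.
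\end{proof}

This completes the proof of Theorem \ref{T:main}(ii).

\section{\bf The Strong Rankin--Selberg Lifting}

\begin{proof}[Proof of Theorem \ref{T:main}(iii)]
We may assume that $\sigma$ and $\Pi_4$ are unitary. If $\sigma$ is dihedral, base change and automorphic induction give the result \cite{AC}. So assume that $\Ad\sigma$ is cuspidal. Let $\omega_4$ be the similitude character of $\Pi_4$, put $\omega=\omega_4\omega_\sigma$, and write $\wedge^2\Pi_4\otimes\omega_4^{-1}={\bf 1}\boxplus\psi_5$.

By \cite{GeT}, there is a cuspidal representation $\pi$ of $H_1$ with $r(\pi_v)=\Pi_{4,v}\otimes\sigma_v$ for all $v$. Its classical parameter is $(\psi_5,\Ad\sigma)$. Let $c$ be its family. A discrete generic orthogonal parameter of dimension $2$ has nontrivial determinant. It follows that $\psi_5$ does not contain $\Ad\sigma$, and that $\psi_5\boxplus\Ad\sigma$ comes from no other classical parameter of $H_1$. As in Lemma \ref{L:small}, it does not contain ${\bf 1}$. So $SI^G_c=SI^{H_2}_c=0$, and
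\[ I^{\tG}_c=b_1T(\Av I^{H_1}_c). \]
By (E4) nothing cancels on the right. Proposition \ref{P:triality} now shows that $\pi$ has a lift $\Pi$. With (E2) and Theorem \ref{T:local}(iii), it also shows that every $\pi_v$ is good.

The weak Ramanujan property for $\sigma$ and $\Pi_4$ \cite{K} implies that the cuspidal summands $\Pi_i$ of $\Pi$ are unitary. So each $\Pi_v$ is generic, which settles the Archimedean places. Next,
\[ L^V(s,\Pi,\wedge^2\otimes\omega^{-1})=L^V(s,\Ad\sigma\times({\bf 1}\boxplus\psi_5))\,L^V(s,\Pi_4,\Sym^2\otimes\omega_4^{-1}) \]
is holomorphic at $s=1$. It is also the product of the $L^V(s,\Pi_i,\wedge^2\otimes\omega^{-1})$ and of the $L^V(s,\Pi_i\times\Pi_j\otimes\omega^{-1})$ for $i<j$. None of these factors vanishes at $s=1$ \cite{Sha}, so none has a pole there. Since $\Pi\simeq\Pi^\vee\otimes\omega$, the $\Pi_i$ are distinct and $\omega$-orthogonal.

Let $v$ be finite. Let $\pm e$ and $\pm f_1,\pm f_2$ be the exponents of $\sigma_v$ and $\Pi_{4,v}$, with $e\geq0$ and $f_1\ge f_2\ge0$. The numbers $2e$, $f_1$ and $f_1+f_2$ are exponents of generic unitary representations, so they are less than $\frac12$. For $\phi=r(\pi_v)$ we get
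\[ x_1+x_2=\max(2e+f_1+f_2,\ 2f_1)<1. \]
Lemma \ref{L:close} gives $\Pi_v=\Pi_{4,v}\otimes\sigma_v$.
\end{proof}

\section{\bf An Application: Spin L-functions}

\begin{proof}[Proof of Corollary \ref{C:L}]
(i) By \eqref{E:goal}, (O1) and (O2), $r(\pi_v)\otimes\tau_v$ is a subquotient of the standard module of $\Pi_v\otimes\tau_v$. By Godement--Jacquet theory, the two have the same $\gamma$-factor, and
\[ L(s,r(\pi_v)\otimes\tau_v)/L(s,\Pi_v\otimes\tau_v) \]
is entire. This ratio is $1$ for almost all $v$. The assertions therefore follow from those for the Rankin--Selberg L-function $L(s,\Pi\times\tau)$.

(ii) Here the L-function is $L(s,\Pi)$. By Proposition \ref{P:generic}, the $1$-dimensional summands of $\Pi$ are distinct characters of order at most $2$. So $L(s,\Pi)$ is entire unless $\Pi$ contains ${\bf 1}$, in which case its only poles are simple ones at $0$ and $1$. We finish as in \cite[\S7]{CG}. If $\Pi$ contains ${\bf 1}$, then almost all $\spin(c(\pi_v))$ have the eigenvalue $1$, so $c(\pi_v)$ meets ${\rm G}_2(\C)$. Conversely, if almost all $c(\pi_v)$ meet ${\rm G}_2(\C)$, then $\Pi={\bf 1}\boxplus\psi$.
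\end{proof}

\end{document}
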